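\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Entropy for actions of free groups under integrable orbit-equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $\rL^1$-orbit-equivalence preserves the $f$-invariant. It is enough that one of the two cocycles has finite Shannon entropy and a finite logarithmic moment. In rank at least two, invariance fails under $\rL^p$-orbit-equivalence for every $p<1$. We also prove a Rudolph--Weiss theorem for the relative $f$-invariant.
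\end{abstract}

\tableofcontents

\section{Introduction}
This paper identifies the exponents $p$ for which $\rL^p$-orbit-equivalence preserves the $f$-invariant, the analogue of Kolmogorov--Sinai entropy for actions of free groups. Bowen and Lin \cite{BL} proved invariance for $p=\infty$ and asked about finite $p$. For non-abelian free groups the answer is that invariance holds exactly when $p\ge 1$. The results are stated in \S\ref{S:intro-f}, after some notation and background.

\subsection{Notation}
Let $G$ be a free group with a basis $S$ of finite size $r$, and let $|g|$ denote word length. We consider probability-measure-preserving (pmp) actions $T=(T^g)_{g\in G}$ on a standard probability space $(X,\mu)$. Two actions are {\bf orbit-equivalent} (OE) if they have the same orbits after one is conjugated by a measure-space isomorphism. We always assume this conjugation has been made. Essentially free actions $T,U$ with the same orbits determine {\bf cocycles} $\alpha,\beta:G\times X\to G$ by
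$$T^gx=U^{\alpha(g,x)}x,\qquad U^gx=T^{\beta(g,x)}x.$$

\subsection{Quantitative orbit equivalence}
For $0<p\le\infty$, the orbit-equivalence is an {\bf $\rL^p$-OE} if all the functions $|\alpha(g,\cdot)|$ and $|\beta(g,\cdot)|$ lie in $\rL^p$. It is {\bf bounded} if this holds for $p=\infty$. It is a {\bf Shannon OE} if all the maps $\alpha(g,\cdot)$ and $\beta(g,\cdot)$ have finite Shannon entropy. The same definitions apply to other finitely generated groups.

Unrestricted orbit-equivalence does not preserve entropy. Austin \cite{Aus} showed that $\rL^1$-OE does, for finitely generated amenable groups. Kerr and Li obtained invariance under Shannon OE for groups with a suitable amenable w-normal subgroup \cite{KL1}, and for finitely generated virtually abelian groups \cite{KL2}. None of these results covers non-abelian free groups.

\subsection{The $f$-invariant}\label{S:intro-f}
Let $\cF$ be a $T$-invariant sigma-algebra. For a partition $\xi$ of finite Shannon entropy, set
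$$F(T,\xi|\cF)=(1-2r)H(\xi|\cF)+\sum_{s\in S}H(\xi\vee T^{s^{-1}}\xi|\cF).$$
Let $f(T|\cF)$ be the infimum of $F(T,\xi|\cF)$ over all such $\xi$ whose translates, together with $\cF$, generate the Borel sigma-algebra modulo null sets. The infimum of the empty set is $+\infty$. We omit $\cF$ when it is trivial, and call $T$ {\bf finitely generated} if it has a generating partition of finite entropy.

Bowen \cite{Bow1} proved that $\inf_\rho F(T,\bigvee_{|g|\le\rho}T^g\xi)$ is the same for all finite-entropy generating partitions $\xi$. So for a finitely generated action, $f(T)\in[-\infty,\infty)$ is his {\bf $f$-invariant}. Likewise $f(T|\cF)$ is the relative $f$-invariant of \cite{Bow2} (see Lemma \ref{L:action}). For a Bernoulli shift, $f$ is the entropy of the base \cite{Bow1}. Since non-trivial Bernoulli shifts over $G$ are all OE \cite{Bow3}, some hypothesis on the cocycles is needed for invariance. The theorem of \cite{BL} assumes that both are bounded. Our main theorem assumes much less, and only of one cocycle.

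\begin{thm}\label{thm:main}
Let $T,U$ be essentially free pmp actions of $G$ with the same orbits. Suppose that for every $s\in S$,
$$H(\alpha(s,\cdot))<\infty\qquad\text{and}\qquad\int\log|\alpha(s,x)|\,d\mu(x)<\infty.$$
If one of the actions is finitely generated then so is the other, and $f(T)=f(U)$. The hypothesis holds whenever each $|\alpha(s,\cdot)|$ is integrable. In particular, $\rL^1$-OE preserves the $f$-invariant.
\end{thm}

This answers Problem 4 of \cite{BL}.\footnote{The opening sentence of the January 2022 version of \cite{BL} mentions $\rL^1$, but the theorem proved there is for bounded OE, and all finite $p$ are listed as open.} No sublinear moment condition can replace integrability.

\begin{thm}\label{thm:sharp}
Let $r\ge2$, and let $\varphi:[0,\infty)\to[0,\infty)$ be concave and non-decreasing with $\varphi(t)/t\to0$. There are finitely generated, essentially free, ergodic actions $T,U$ of $G$ with the same orbits such that $f(T)\ne f(U)$ and
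$$\int\varphi(|\alpha(g,x)|)+\varphi(|\beta(g,x)|)\,d\mu(x)<\infty\qquad\text{for all }g\in G.$$
If $r\ge3$, then $T$ can be any Bernoulli shift with a finite non-trivial base, and $U$ can be given a generating partition of arbitrarily small entropy.
\end{thm}

Taking $\varphi(t)=t^p$ shows that $\rL^p$-OE does not preserve $f$ when $p<1$. It also shows that the entropy hypothesis of Theorem \ref{thm:main} cannot be removed. On the other hand, no hypothesis at all is needed after conditioning on the cocycles. This settles the part of \cite[Problem 1]{BL} that concerns the $f$-invariant.

\begin{thm}\label{thm:RW}
Let $T,U$ be essentially free pmp actions of $G$ with the same orbits. Let $\cF$ be a $T$-invariant sigma-algebra for which every $\alpha(g,\cdot)$ is measurable. Then $\cF$ is $U$-invariant and $f(T|\cF)=f(U|\cF)$.
\end{thm}

\begin{remark}
We do not know whether the logarithmic moment can be removed from Theorem \ref{thm:main}. Thus invariance under arbitrary Shannon OE remains open. Proposition \ref{P:handles} shows that in any counterexample one of the cocycles has length greater than $L$ with probability at least $c/\log L$, for some $c>0$ and all large $L$.
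\end{remark}

\subsection{Related literature}
For $G=\ZZ$, integrable OE forces flip-conjugacy \cite{Bel}. Carderi, Joseph, Le Ma\^itre and Tessera \cite{CJLT} showed that this fails under every sublinear moment condition. Entropy for $\ZZ$ survives down to a logarithmic moment by \cite{KL2}, and Correia \cite{Cor} showed that this is essentially optimal. Theorem \ref{thm:sharp} says that the threshold is much higher in rank $r\ge2$.

Theorem \ref{thm:RW} is modelled on the theorem of Rudolph and Weiss for amenable groups \cite{RW}. Seward proved a version for Rokhlin entropy \cite{Sew}.

Several of our tools have earlier sources. Folds are due to Stallings \cite{Sta}, and Gaboriau used them in the measured setting to compute the cost of a treeing \cite{Gab}. Lemma \ref{L:refine} adapts Bowen's proof that $f$ is well defined \cite{Bow1}. Lemma \ref{L:handles} is a measured form of Puder's description of free factors by identifications in core graphs \cite{Pud}. The idea of recovering words from their lengths alone appears in work of Plandowski and Rytter on word equations \cite{PR}. Shomroni \cite{Sho} studies entropy as an Euler characteristic on finite core graphs, with different applications to the $f$-invariant.

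\subsection{Outline of the proof and paper}
The proof in \cite{BL} counts periodic points of a subshift of finite type. We work instead with the two tree structures that $T$ and $U$ place on each orbit, and we do not use the theorem of \cite{BL}.

After fixing notation in \S\ref{S:prelim}, we define in \S\ref{S:trees} the $f$-invariant of a measurable family of trees, as vertex entropy minus edge entropy. In \S\ref{S:fold} we show that it is unchanged by folding. Finitely many folds turn the tree of $T$ into one that contains most of the edges of $U$. This already gives Theorem \ref{thm:RW}.

For Theorem \ref{thm:main} we must also pay for the information stored in the few remaining edges. These edges represent long words, but it suffices to record their \emph{lengths}, because the letters can be read from the cocycle. This is why a logarithmic moment is enough. The two inequalities are proved in \S\ref{S:main}. Theorem \ref{thm:sharp} is proved in \S\ref{S:sharp}, and Appendix \ref{S:open} lists open problems.

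\section{Standard hypotheses and notation}\label{S:prelim}

\begin{defn}
The {\bf standard hypotheses}, in force through \S\ref{S:main}, are that $T,U$ are essentially free pmp actions of $G$ on $(X,\mu)$ with the same orbits, and that $\cF$ is a sigma-algebra invariant under both. All sets, maps and choices are Borel, and null sets are discarded.
\end{defn}

A non-trivial $\cF$ is needed only for Theorem \ref{thm:RW}. Let $\Lambda$ be the countable group generated by all $T^g$ and $U^g$. Let $z:X\to Z$ be the $\Lambda$-factor map corresponding to $\cF$, and write $\mu=\int\mu_z\,dz$ for the disintegration.

A {\bf space} is a subset of $X\times\{1,\dots,N\}$ for some $N$. The first coordinate of a point is its {\bf position}. The measures $\mu,\mu_z$ (times counting measure) and the map $z$ extend to spaces. Any Borel set that maps to $X$ with fibers of bounded size can be regarded as a space.

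A map $\phi$ between spaces is {\bf bounded} if there is a finite set $K\subset\Lambda$ such that the position of $\phi(y)$ is always obtained from that of $y$ by an element of $K$. Injective bounded maps preserve $\mu$. An injective bounded map is {\bf rigid} if $z\circ\phi=\lambda\circ z$ for a single $\lambda\in\Lambda$. It then carries $\mu_z$ to $\mu_{\lambda z}$. The domain of any bounded map splits into finitely many sets on which the map is rigid. When $\cF$ is trivial, every injective bounded map is rigid.

Put $\psi(t)=-t\log t$. From now on, a {\bf partition} $\eta$ of a space $A$ is countable and satisfies $\sum_{C\in\eta}\psi(\mu(C))<\infty$. This class is closed under finite joins and under pullback by bounded maps. Through \S\ref{S:main} we suppress $\cF$ in entropies and write
$$H(\eta)=\int\sum_{C\in\eta}\psi(\mu_z(C))\,dz,\qquad H(\eta'|\eta)=H(\eta\vee\eta')-H(\eta).$$
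We write $H_B$ for the entropy of the restriction to $B\subset A$. Note that $\mu(A)$ need not be $1$. We use the following facts.
\begin{enumerate}
\item[(E1)] Rigid bijections preserve $H$. If $B$ is a union of cells of $\eta$, then $H(\eta)=H_B(\eta)+H_{A\setminus B}(\eta)$.
\item[(E2)] $H(\eta'|\eta)$ is $\mu(A)$ times the usual conditional entropy of $\eta'$ given $\eta$ and $z$, for the normalized measure on $A$. So the usual inequalities hold for it.
\item[(E3)] For a fixed partition $\eta$ of $X$, $H_B(\eta)\to H(\eta)$ as $\mu(B)\to1$. This follows from dominated convergence, since $\psi(a)\le\psi(b)+b$ for $0\le a\le b\le1$.
\item[(E4)] Suppose $\cF$ is trivial. If $w_C>0$ and $\sum_Cw_C\le1$, then
$$H(\eta)\le\psi(\mu(A))+\sum_{C\in\eta}\mu(C)\log(1/w_C).$$
If $B\subset A$ and $\mu(A)\le2$, then $H(\{B,A\setminus B\}|\{A\})\le\psi(\mu(B))+2\mu(B)$.
\end{enumerate}

\section{The $f$-invariant of a tree}\label{S:trees}

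\subsection{Labelings}

\begin{defn}
A {\bf tree} $\G=(V,E,o,t)$ consists of spaces $V,E$ and bounded maps $o,t:E\to V$, such that the vertices and edges positioned in any one orbit form a tree in the usual sense. Its degrees are automatically bounded. Put $\chi(\G)=\mu(V)-\mu(E)$. A {\bf treeing} is a tree with $V=X$.
\end{defn}

The treeing $\G_T$ has edge set $X\times S$, where $(x,s)$ goes from $x$ to $T^sx$. Thus $\chi(\G_T)=1-r$. We call its edges {\bf $T$-edges}, and define $\G_U$ and $U$-edges in the same way.

\begin{defn}
A partition $\theta$ of $E$ is {\bf proper} if $o$ and $t$ are rigid on each of its cells. In this case $\theta^*$ is the partition of $V$ generated by the sets $o(C)$ and $t(C)$, $C\in\theta$. A {\bf labeling} is a pair $(\eta,\theta)$, where $\theta$ is proper and $\eta$ is a partition of $V$ refining $\theta^*$. It is {\bf generating} if, off a null set, each vertex $v$ is determined by $z(v)$ and the isomorphism class of the labeled oriented tree rooted at $v$. Define
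$$f(\G)=\inf\{H(\eta)-H(\theta):~(\eta,\theta)\text{ is a generating labeling}\}.$$
\end{defn}

\begin{lem}\label{L:star}
If $(\eta,\theta)$ is a labeling and $\theta'$ refines $\theta$, then
$$H(\theta'^*|\eta)\le H(\theta'|\theta\vee o^{-1}\eta)+H(\theta'|\theta\vee t^{-1}\eta).$$
\end{lem}
\begin{proof}
For $C\in\theta$ and $\iota\in\{o,t\}$, partition $V$ into $V\setminus\iota(C)$ and the sets $\iota(C')$ with $C'\in\theta'$, $C'\subset C$. The join of all these partitions is $\theta'^*$. Since $\iota(C)$ is a union of cells of $\eta$ and $\iota$ is rigid on $C$, the conditional entropy of this partition given $\eta$ is $H_C(\theta'|\iota^{-1}\eta)$. Sum over $C$ and $\iota$.
\end{proof}

\begin{lem}\label{L:refine}
Let $\eta_0,\theta_0$ be partitions of $V,E$. The infimum defining $f(\G)$ is unchanged if we require that $\eta$ refine $\eta_0$ and $\theta$ refine $\theta_0$.
\end{lem}
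\begin{proof}
Let $(\eta,\theta)$ be a generating labeling. Put $\theta_1=\theta\vee o^{-1}\eta\vee t^{-1}\eta$ and $\eta_1=\eta\vee\theta_1^*$. By Lemma \ref{L:star},
$$H(\eta_1)-H(\eta)\le H(t^{-1}\eta|\theta\vee o^{-1}\eta)+H(o^{-1}\eta|\theta)=H(\theta_1)-H(\theta).$$
Iterating gives labelings $(\eta_n,\theta_n)$, $n\ge1$, with $H(\eta_n)-H(\theta_n)\le H(\eta)-H(\theta)$, where $\eta_n$ records the labeled ball of radius $n$.

Let $\kappa=\eta_0\vee(\theta\vee\theta_0)^*$. Then $(\eta_n\vee\kappa,\theta_n\vee\theta_0)$ is a generating labeling, and
$$H(\eta_n\vee\kappa)-H(\theta_n\vee\theta_0)\le H(\eta)-H(\theta)+H(\kappa|\eta_n).$$
The last term tends to $0$, because $z$ and the increasing partitions $\eta_n$ together separate points.
\end{proof}

In computing $f(\G)$ we may therefore assume that finitely many given sets are unions of cells, and that finitely many given bounded maps are rigid on cells. It follows that $f(\G)$ is unchanged by reversing a set of edges, and by an isomorphism that is bounded on vertices and edges. We identify trees that differ in these ways.

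\subsection{Comparison with actions}

The next lemma bounds $f$ for trees that nearly coincide with $\G_U$. It holds equally with $T$ in place of $U$.

\begin{lem}\label{L:estimate}
Let $\xi$ be a partition of $X$. For each $n$, let $\G_n$ be a tree with vertex set $V_n\supset X$ and edge set $P_n\sqcup Q_n$, where $P_n$ consists of $U$-edges and $\mu(P_n)\to r$. Let $\theta_n$ be a proper partition consisting of the $r$ sets $P_n\cap(X\times\{s\})$ and a partition of $Q_n$. Extend $\xi$ to $V_n$ by adding the cell $V_n\setminus X$, and suppose $(\xi\vee\theta_n^*,\theta_n)$ is generating. Assume one of the following.
\begin{enumerate}
\item[(a)] $\cF$ is trivial, $\mu(V_n)\to1$, $\mu(Q_n)\to0$ and $H_{Q_n}(\theta_n)\to0$.
\item[(b)] $V_n=X$, and $o(C),t(C)\in\cF$ for all $C\in\theta_n$.
\end{enumerate}
Then $\limsup_nf(\G_n)\le F(U,\xi|\cF)$.
\end{lem}
\begin{proof}
Drop the index $n$. Write $P_s=\{x:(x,s)\in P\}$, $\xi_s=U^{s^{-1}}\xi$ and $\eta=\xi\vee\theta^*$. Let $\theta'$ be obtained from $\theta$ by refining it on $P$ by $o^{-1}\xi\vee t^{-1}\xi$. Then $H(\theta')=H_Q(\theta)+\sum_sH_{P_s}(\xi\vee\xi_s)$, and Lemma \ref{L:star} gives
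$$H(\eta\vee\theta'^*)\le H(\eta)+\sum_s\big(H_{P_s}(\xi_s|\xi)+H_{P_s}(\xi|\xi_s)\big).$$
Subtracting,
$$f(\G)\le H(\eta)-H_Q(\theta)-\sum_s\big(H_{P_s}(\xi)+H_{P_s}(\xi_s)-H_{P_s}(\xi\vee\xi_s)\big).$$
By (E3), the sum tends to $\sum_s(2H_X(\xi)-H_X(\xi\vee\xi_s))$. So it suffices to show $H(\eta)-H_Q(\theta)\le H_X(\xi)+o(1)$.

In case (b), $H(\eta)=H_X(\xi)$ and $H_Q(\theta)=0$. In case (a), apply the second part of (E4) to $o(C)$ and $t(C)$ for each cell $C\subset Q$, and to their complements for each of the $r$ cells $C\subset P$. This gives
$$H(\eta)\le H_X(\xi)+\psi(\mu(V\setminus X))+2H_Q(\theta)+4\mu(Q)+o(1)=H_X(\xi)+o(1).\qedhere$$
\end{proof}

\begin{lem}\label{L:action}
We have $f(\G_U)=f(U|\cF)$, and the infimum defining $f(U|\cF)$ may be restricted to partitions refining any given partition. The same holds for $T$.
\end{lem}
\begin{proof}
Lemma \ref{L:estimate}(b) with $\G_n=\G_U$ gives $f(\G_U)\le f(U|\cF)$. Conversely, by Lemma \ref{L:refine} it is enough to consider generating labelings $(\eta,\theta)$ in which $\eta$ refines the given partition and each $X\times\{s\}$ is a union of cells of $\theta$. View the restriction of $\theta$ to $X\times\{s\}$ as a partition $\theta_s$ of $X$. Both $\eta$ and $U^{s^{-1}}\eta$ refine $\theta_s$. Hence $\eta$ generates relative to $\cF$, and
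$$H(\eta\vee U^{s^{-1}}\eta)\le2H(\eta)-H(\theta_s).$$
Summing over $s$ gives $F(U,\eta|\cF)\le H(\eta)-H(\theta)$.
\end{proof}

\subsection{Collapsing edges}

\begin{lem}\label{L:collapse}
Let $M\subset E$, and suppose the components of $(V,M)$ have bounded size. Let $\G/M$ be the tree obtained by collapsing each component to a vertex. Then $f(\G/M)=f(\G)$ and $\chi(\G/M)=\chi(\G)$.
\end{lem}
\begin{proof}
By collapsing one edge of each component at a time, we may assume that $M$ is a matching. Then $\G/M$ has vertex set $V\setminus t(M)$ and edge set $E\setminus M$, with $t(m)$ moved to $o(m)$ for $m\in M$. Call its endpoint maps $\bar o,\bar t$. The statement about $\chi$ is clear.

Let $(\eta,\theta)$ be a generating labeling of $\G$ such that $M$ is a union of cells and $\bar o,\bar t$ are rigid on the other cells. Let $\bar\theta$ be the restriction of $\theta$ to $E\setminus M$. Let $\bar\eta$ agree with $\eta$ on unmatched vertices, and give $o(m)$ the pair of $\eta$-labels of $o(m)$ and $t(m)$. This is a labeling of $\G/M$. It is generating, since the labeled tree $\G$ can be recovered from it. On $M$, both $o^{-1}\eta$ and $t^{-1}\eta$ refine $\theta$, so
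$$H_{o(M)}(\bar\eta)=H_M(o^{-1}\eta\vee t^{-1}\eta)\le H_{o(M)}(\eta)+H_{t(M)}(\eta)-H_M(\theta).$$
Thus $H(\bar\eta)-H(\bar\theta)\le H(\eta)-H(\theta)$, and $f(\G/M)\le f(\G)$.

Conversely, let $(\bar\eta,\bar\theta)$ be a generating labeling of $\G/M$. We may assume that $o(M)$ is a union of cells $D\in\bar\eta$, and that $o,t$ are rigid on each $M_D=M\cap o^{-1}(D)$. We may also assume that $o,t$ are rigid on each $C\in\bar\theta$, and that each of $o(C),t(C)$ is contained in $t(M)$ or disjoint from it. Add the cells $M_D$ to $\bar\theta$ and the cells $t(M_D)$ to $\bar\eta$. The result is a generating labeling of $\G$. Both entropies have increased by $H_{o(M)}(\bar\eta)$, so $f(\G)\le f(\G/M)$.
\end{proof}

\section{Folding}\label{S:fold}

\subsection{Simple folds}
Suppose we are given a family of vertex-disjoint paths $w,v,w'$ of length two in a tree. The corresponding {\bf simple fold} identifies $w$ with $w'$, and the two edges with each other, in each path. Collapsing the paths before the fold gives the same tree as collapsing their images after it. So the result is a tree, and by Lemma \ref{L:collapse} a simple fold preserves $f$ and $\chi$.

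A {\bf morphism} of trees is a pair of bounded maps, on vertices and on edges, that respects incidence.

\begin{prop}\label{P:fold}
Let $p:\Delta\to\G$ be a surjective morphism of trees. Suppose there is $D$ such that any two vertices with the same image are at distance at most $D$. Then $p$ is a composition of finitely many simple folds. In particular, $f(\Delta)=f(\G)$ and $\chi(\Delta)=\chi(\G)$.
\end{prop}
\begin{proof}
Since degrees are bounded, the edges of $\G$ can be partitioned into finitely many Borel matchings \cite{KST}. Fix one of them. Over each of its edges, choose a pair of adjacent edges of $\Delta$, if there is one. These pairs define a simple fold through which $p$ factors. The fibers of $p$ have bounded size, so after finitely many repetitions no such pairs remain over this matching. Do this for each matching in turn, and call the whole procedure a round.

Two adjacent edges that have the same image at the start of a round are identified by its end. If two distinct vertices have the same image, then the geodesic between them contains such a pair of edges, because $\G$ is a tree. So a round decreases their distance. After $D$ rounds the induced map to $\G$ is injective on vertices, and hence is an isomorphism.
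\end{proof}

\subsection{Convex hulls}\label{S:hull}
The {\bf length} of the $T$-edge $(x,s)$ is $|\alpha(s,x)|$, the distance between its endpoints in $\G_U$. Let $A$ be a set of $T$-edges of bounded length. Form $\Delta_A$ from $\G_T$ by replacing each edge of $A$ with a new copy of the $\G_U$-geodesic between its endpoints. We call these paths {\bf strands}. The components of $(X,A)$ are {\bf clusters}.

Form $\G_A$ from $\Delta_A$ by identifying, within each cluster, all copies of the same vertex or edge of $\G_U$. Thus each cluster is replaced with a copy of its convex hull in $\G_U$. These copies are disjoint, and they are joined by the $T$-edges outside $A$. So $\G_A$ is a tree. Its vertex set contains $X$, and we call these vertices {\bf principal}. Let $P_A$ be the set of $U$-edges whose endpoints lie in the same cluster. These are exactly the hull edges with two principal endpoints.

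Call $A$ {\bf tame} if, in addition, there is $D$ such that any two edges of $A$ whose $\G_U$-geodesics meet are within distance $D$ in $\G_T$.

\begin{lem}\label{L:hull}
If $A$ is tame then $f(\G_A)=f(\G_T)$ and $\chi(\G_A)=1-r$. There are tame sets $A_n$ with $\mu(P_{A_n})\to r$, such that whether $(x,s)\in A_n$ depends only on $s$ and $\alpha(\cdot,x)$.
\end{lem}
\begin{proof}
Collapsing all but the last edge of each strand turns $\Delta_A$ into $\G_T$. Tameness implies that the quotient map $\Delta_A\to\G_A$ satisfies the hypothesis of Proposition \ref{P:fold}. This proves the first statement.

The geodesic of a $T$-edge meets those of only finitely many $T$-edges of length at most $n$. Let $A_n$ consist of the $T$-edges of length at most $n$ for which all of these lie within $\G_T$-distance $D_n$. This set is tame, and $\mu(A_n)\to r$ if $D_n$ grows fast enough. The endpoints of a $U$-edge are joined by a finite path in $\G_T$. The probability that this path lies in $A_n$ tends to $1$, so $\mu(P_{A_n})\to r$.
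\end{proof}

\begin{prop}\label{P:exchange}
There are treeings $W_n$ with the following properties.
\begin{enumerate}
\item $f(W_n)=f(\G_T)$.
\item For each $n$, the path metrics of $W_n$ and $\G_T$ are bi-Lipschitz equivalent.
\item The measure of the set of $U$-edges that belong to $W_n$ tends to $r$.
\item Whether $x$ is adjacent to $T^gx$ in $W_n$ depends only on $g$ and $\alpha(\cdot,x)$.
\end{enumerate}
The same holds with the roles of $T$ and $U$ exchanged.
\end{prop}
\begin{proof}
Fix an order on $S\cup S^{-1}$. The edges at a non-principal vertex of $\G_{A_n}$ are hull edges, so they correspond to distinct letters. At each such vertex choose the first edge that leads closer to $X$. The chosen edges form components of bounded size, each with exactly one principal vertex. Collapse them to obtain $W_n$.

Lemmas \ref{L:collapse} and \ref{L:hull} give (1) and (3). In passing from $\G_T$ to $\Delta_{A_n}$, to $\G_{A_n}$, and to $W_n$, each step changes distances between principal vertices by a bounded factor. This gives (2). The construction uses only the pair of trees on the orbit, which as seen from $x$ is described by $\alpha(\cdot,x)$. This gives (4).
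\end{proof}

\subsection{Proof of Theorem \ref{thm:RW}}
\begin{proof}
The set $\{x:\beta(h,x)=g\}=\{x:\alpha(g,x)=h\}$ is in $\cF$, and $U^h=T^g$ on it. So $\cF$ is $U$-invariant and the hypotheses are symmetric in $T$ and $U$. It therefore suffices to prove $f(\G_T)\le F(U,\xi|\cF)$ whenever $\xi$ generates for $U$ relative to $\cF$.

Take $W_n$ from Proposition \ref{P:exchange}, and let $P_n$ be the set of its $U$-edges. Choose one element from each pair $\{g,g^{-1}\}$ with $g\ne e$. Orient every other edge of $W_n$ from $x$ to $T^gx$ with $g$ a chosen element, and label it by $g$. Together with the generator labels on $P_n$, this is a finite proper partition $\theta_n$. By property (4), it satisfies condition (b) of Lemma \ref{L:estimate}.

The point $z(x)$ determines $\alpha(\cdot,x)$ and $\beta(\cdot,x)$. So from $z(x)$ and the labeled tree rooted at $x$ we can find, for each vertex, the element $h$ for which that vertex is $U^hx$. We then know $\xi(U^hx)$ for all $h$, which together with $z(x)$ determines $x$. The labeling is thus generating, and Lemma \ref{L:estimate} applies.
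\end{proof}

\section{Invariance under integrable orbit-equivalence}\label{S:main}

In this section $\cF$ is trivial and $\alpha(s,\cdot)$ has finite entropy for each $s\in S$. Since $\alpha(s^{-1},x)=\alpha(s,T^{s^{-1}}x)^{-1}$, the same holds for $s\in S^{-1}$. Put
$$\tau(L)=\sum_{s\in S}\mu\{x:|\alpha(s,x)|>L\}.$$
Call a partition $\xi$ {\bf adapted} if $\xi(x)$ determines $\alpha(s,x)$ for all $s\in S\cup S^{-1}$. For such $\xi$, the cocycle identity shows that each of the names $(\xi(T^gx))_g$ and $(\xi(U^gx))_g$ determines $\alpha(\cdot,x)$, and hence the other name. So an adapted partition generates for $T$ if and only if it generates for $U$. By Lemma \ref{L:action}, both $f(T)$ and $f(U)$ are infima over adapted generating partitions.

\subsection{Arcs}

\begin{prop}\label{P:arcs}
If $\log|\alpha(s,\cdot)|$ is integrable for each $s\in S$, then $f(T)\le f(U)$.
\end{prop}
\begin{proof}
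Fix an adapted generating partition $\xi$. Let $A=A_n$ be as in Lemma \ref{L:hull}. Put $P=P_A$ and $\eps=r-\mu(P)$, so that $\eps\to0$ as $n\to\infty$.

A non-principal vertex of $\G_A$ is interior to the image of a strand, so it has degree at least $2$. A {\bf node} is a vertex that is principal or has degree at least $3$. The nodes cut the hulls into paths. Those paths that are not edges of $P$ will be called {\bf arcs}. Strands are geodesics with principal endpoints, so a strand that uses one edge of an arc traverses the whole arc. In particular, arcs have bounded length.

Orient the arcs and collapse all but the last edge of each. This gives a tree $\G$ with $f(\G)=f(T)$ and $\chi(\G)=1-r$. Its vertex set is $X\sqcup B$, where $B$ is the set of non-principal nodes. Its edge set is $P\sqcup Q$, where $Q$ consists of the arcs and the $T$-edges outside $A$.

The value of $\chi$ gives $\mu(Q)-\mu(B)=\eps$. Each vertex of $B$ meets at least three edges of $Q$, so $3\mu(B)\le2\mu(Q)$. Hence
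\begin{equation}\label{E:small}
\mu(Q)\le3\eps,\qquad\mu(B)\le2\eps.
\end{equation}

\noindent{\bf Claim 1}. For every $L$, the arcs of length greater than $L$ have measure at most $3\tau(L)$.

\begin{proof}[Proof of Claim 1]
Let $Q'$ be the set of arcs that are traversed by no strand of length at most $L$. It contains every arc longer than $L$. Let $B'\subset B$ be the set of vertices all of whose edges lie in $Q'$. Then $3\mu(B')\le2\mu(Q')$.

Delete $Q'$ and $B'$ from $\G$, and add the edges of $A$ of length greater than $L$, attached at their principal endpoints. In the new graph, the endpoints of every $T$-edge are still connected. Every remaining vertex of $B$ lies on a short strand, and so is connected to $X$. At each such vertex, contract one edge leading closer to $X$. We obtain a graph on $X$ that connects every orbit, and its edge set has measure at most
$$\mu(P)+\mu(Q)-\mu(Q')+\tau(L)-\mu(B\setminus B')=r-\mu(Q')+\mu(B')+\tau(L).$$
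By Gaboriau's theorem \cite{Gab}, a graph that connects the orbits of an essentially free pmp action of $G$ has edge measure at least $r$. So $\mu(Q')/3\le\mu(Q')-\mu(B')\le\tau(L)$.
\end{proof}

Define a partition $\theta$ of the edges of $\G$ as follows. Label an edge of $P$, or a $T$-edge outside $A$, by its type and its generator. Label an arc by its length $\ell$ and by the first and last letters of the word it spells in $\G_U$. Since each hull is a copy of a subtree of $\G_U$, the maps $o,t$ are injective on cells. So $\theta$ is proper.

\medskip
\noindent{\bf Claim 2}. $H_Q(\theta)\to0$ as $n\to\infty$.

\begin{proof}[Proof of Claim 2]
Apply (E4) with weight $1/(2r)$ for each cell of $T$-edges, and weight $1/(16r^2\ell^2)$ for each cell of arcs of length $\ell$. This gives
$$H_Q(\theta)\le\psi(\mu(Q))+\mu(Q)\log(16r^2)+2\int_{\rm arcs}\log\ell\,d\mu.$$
By (\ref{E:small}) and Claim 1,
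$$\int_{\rm arcs}\log\ell\,d\mu\le3\int_0^\infty\min\{\eps,\tau(e^u)\}\,du.$$
The hypothesis says that $\int_0^\infty\tau(e^u)\,du<\infty$, so the right side tends to $0$ with $\eps$.
\end{proof}

\noindent{\bf Claim 3}. The labeling $(\xi\vee\theta^*,\theta)$ is generating.

\begin{proof}[Proof of Claim 3]
Given a principal vertex $x$ and $s\in S\cup S^{-1}$, we locate $T^sx$ in the labeled tree. If the $T$-edge between $x$ and $T^sx$ is not in $A$, then it is present in $\G$ and its label identifies it. Otherwise, read the reduced word $\alpha(s,x)$ from $\xi(x)$ and follow it through the hull. At each node, the next letter determines which arc or edge of $P$ to take. The label of that edge says how many letters it uses. When the word is exhausted we are at $T^sx$.

By iteration, the labeled tree rooted at $x$ determines $\xi(T^gx)$ for all $g$, and hence determines $x$. A vertex of $B$ is determined by a principal vertex and the labels along the path between them.
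\end{proof}

Lemma \ref{L:estimate}(a) now gives $f(T)\le F(U,\xi)$. Take the infimum over $\xi$.
\end{proof}

\subsection{Handles}

For the reverse inequality we cannot simply exchange $T$ and $U$, since nothing is assumed about $\beta$. Instead we complete a large set of short $T$-edges to a tree using edges that are cheap to describe.

For a set $A$ of $T$-edges of bounded length, let $\Sigma_A\subset\Delta_A$ be the forest consisting of $X$ and the strands of $A$. A {\bf handle} is a new edge joining two vertices of $\Sigma_A$ that are copies of the same vertex of $\G_U$.

\begin{lem}\label{L:handles}
Suppose $A$ is contained in a treeing $W$ whose metric is bi-Lipschitz equivalent to that of $\G_U$. Then there are a set $\cH$ of handles and a set $R$ of $U$-edges such that $\Delta'=\Sigma_A\cup\cH\cup R$ is a tree with $f(\Delta')=f(U)$ and $\chi(\Delta')=1-r$. Each vertex is the origin of at most one handle and the terminus of at most one handle.
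\end{lem}
\begin{proof}
Replace every edge of $W$ with a copy of its $\G_U$-geodesic. This gives a tree $\Delta_0$ containing $\Sigma=\Sigma_A$, and a surjective morphism $\Delta_0\to\G_U$. By the bi-Lipschitz hypothesis, its vertex fibers have bounded diameter. Proposition \ref{P:fold} factors it into simple folds
$$\Delta_0\to\Delta_1\to\cdots\to\Delta_m=\G_U.$$
Let $\Sigma_i$ be the image of $\Sigma$ in $\Delta_i$. We construct sets of handles $\emptyset=\cH_0\subset\cdots\subset\cH_m$ and constants $D_i$ such that:
\begin{enumerate}
\item[(i)] the two ends of each handle in $\cH_i$ have the same image in $\Sigma_i$;
\item[(ii)] $\Sigma\cup\cH_i$ is a forest;
\item[(iii)] vertices with the same image in $\Sigma_i$ are within distance $D_i$ in $\Sigma\cup\cH_i$.
\end{enumerate}

Suppose $\cH_i$ is given. Consider each path $w,v,w'$ that is folded in $\Delta_i\to\Delta_{i+1}$. If $w,w'\in\Sigma_i$ but the path is not contained in $\Sigma_i$, add one handle, joining a preimage of $w$ in $\Sigma$ to a preimage of $w'$. This defines $\cH_{i+1}$, and (i) is clear.

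A cycle in $\Sigma\cup\cH_{i+1}$ would have to use a new handle. Map it to $\Delta_i$, sending old handles to points and each new handle to its path $w,v,w'$. These paths are disjoint, and each contains an edge outside $\Sigma_i$. We would get a closed walk in a tree that crosses some edge exactly once, which is impossible. This proves (ii).

For (iii), take two vertices with the same image in $\Sigma_{i+1}$ but different images $w,w'$ in $\Sigma_i$. If the path $w,v,w'$ lies in $\Sigma_i$, lift its two edges to $\Sigma$. Otherwise use the new handle. In both cases the distance is at most $D_{i+1}=3D_i+2$.

The components formed by the edges of $\cH_m$ alone lie in fibers over $\G_U$, so they are trees of bounded size. Replace each one with a directed path on the same vertices, and call the resulting set of handles $\cH$. Properties (i)--(iii) persist, with a larger constant.

By (i) and (iii), the components of $\Sigma\cup\cH$ correspond bijectively to those of $\Sigma_m$, which is a spanning subforest of $\G_U$. Let $R$ be the set of $U$-edges outside $\Sigma_m$, attached at principal vertices. Then $\Delta'=\Sigma\cup\cH\cup R$ is a tree. By (iii), the morphism $\Delta'/\cH\to\G_U$ satisfies the hypothesis of Proposition \ref{P:fold}. With Lemma \ref{L:collapse}, this gives the values of $f$ and $\chi$.
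\end{proof}

\begin{prop}\label{P:handles}
If $\liminf_{L\to\infty}\tau(L)\log L=0$, then $f(U)\le f(T)$.
\end{prop}
\begin{proof}
Fix an adapted generating partition $\xi$ and an integer $L\ge2$. By Proposition \ref{P:exchange} with $T$ and $U$ exchanged, there is a treeing, bi-Lipschitz equivalent to $\G_U$, that contains all $T$-edges outside a set of measure $1/L$. Let $A$ be the set of its $T$-edges of length at most $L$. Then
$$\eps:=r-\mu(A)\le\tau(L)+1/L.$$

Take $\Delta'$ from Lemma \ref{L:handles}. Collapse all but the last edge of each strand, which moves the interior vertices of the strand of $(x,s)$ to $x$. We obtain a treeing $\G$ with $f(\G)=f(U)$ and edge set $A\sqcup Q$, where $Q=\cH\sqcup R$. Since $\chi(\G)=1-r$, we have $\mu(Q)=\eps$.

Give each vertex of $\Sigma_A$ an address. A principal vertex has address $0$, and the $j$-th interior vertex of the strand of $(x,s)$ has address $(s,j)$. There are at most $rL$ addresses. Label each handle by the addresses of its two ends, and each edge of $A$ or $R$ by its type and its generator. By the last sentence of Lemma \ref{L:handles}, this partition $\theta$ is proper. It has at most $2r^2L^2$ cells in $Q$, so
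$$H_Q(\theta)\le\psi(\eps)+\eps\log(2r^2L^2).$$
By hypothesis, this tends to $0$ along a sequence $L\to\infty$.

It remains to check that $(\xi\vee\theta^*,\theta)$ is generating. For each edge of $\G$, from $x$ to $x'$ say, we can read off the element $h$ with $x'=U^hx$. For an edge of $R$ it is the label, and for an edge of $A$ it is determined by the label and $\xi(x)$. For a handle, the addresses together with $\xi(x)$ and $\xi(x')$ determine words $u,u'$ such that its ends are copies of $U^ux$ and $U^{u'}x'$. These points coincide, so $h=u'^{-1}u$. The labeled tree rooted at $x$ therefore determines $\xi(U^hx)$ for all $h$, and hence $x$.

Lemma \ref{L:estimate}(a), with $T$ in place of $U$, gives $f(U)\le F(T,\xi)$. Take the infimum over $\xi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\begin{proof}
Joining a generating partition for either action with the maps $\alpha(s,\cdot)$, $s\in S\cup S^{-1}$, gives an adapted partition, which generates for both. So if one action is finitely generated, both are. Proposition \ref{P:arcs} gives $f(T)\le f(U)$. The logarithmic moment implies $\tau(L)\log L\to0$, so Proposition \ref{P:handles} gives $f(U)\le f(T)$.

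Finally, suppose $|\alpha(s,\cdot)|$ is integrable. Then so is its logarithm. The weights $w_g=\frac12(4r)^{-|g|}$ sum to at most $1$, so the inequality in (E4) gives
$$H(\alpha(s,\cdot))\le\log2+\log(4r)\int|\alpha(s,x)|\,d\mu(x)<\infty.\qedhere$$
\end{proof}

\section{Sublinear moments}\label{S:sharp}

We modify one generator on a sparse set, so that the new edges record a given partition. The words used in the modification form a new partition, which is recorded in turn on a much sparser set. In the limit, all the information has been moved into the edges.

Until the last step, assume $r\ge3$ and fix distinct $a,b,c\in S$. Let $T$ be a Bernoulli shift with a finite non-trivial base. Then $T^a$ is ergodic and aperiodic. The Koopman representation of $K=\langle a,b\rangle$ on the mean-zero functions in $\rL^2(X)$ is a multiple of the regular representation. So by Kesten's theorem \cite{Kes}, the average $M$ of the four operators given by $a^{\pm1},b^{\pm1}$ has norm $\rho<1$ on that subspace. Entropy in this section is ordinary Shannon entropy.

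\begin{lem}\label{L:store}
Let $\xi$ be a finite partition of $X$, let $\mu(Y_0)\le1/20$, and let $\delta>0$. There are a finite partition $\zeta$ with $H(\zeta)<\delta$ and a map $\omega:X\to K$ with finite range such that:
\begin{enumerate}
\item $\pi(x)=T^{\omega(x)}x$ is an involution whose support $Y$ is disjoint from $Y_0$;
\item $\mu(Y)<\delta$ and $\int_Y\varphi(|\omega|)\,d\mu<\delta$;
\item if an automorphism $R$ agrees with $T^c\pi$ on $Y$, then every sigma-algebra that contains $\zeta$ and is invariant under $T^a$ and $R$ contains $\xi$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $q\ge2$ bound the number of cells of $\xi$. Let $N\ge20$ be large and put $m=2q^{4N+1}$.

\emph{Sources.} Let $B$ be a maximal subset of $X\setminus Y_0$ whose translates $T^{a^j}B$, $0\le j<N$, are disjoint. Then $\mu(B)\le1/N$, and every point outside $Y_0$ is within $N$ steps of $B$ along $T^a$. Split $B$ into sets $B_1,\dots,B_m$ of measure at most $1/(10m)$, on each of which the name $(\xi(T^{a^j}x))_{|j|\le2N}$ is constant. This is possible because $q^{4N+1}+10m/N\le m$.

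\emph{Targets.} By Rokhlin's lemma there is a set $D$ whose translates $T^{a^j}D$, $0\le j<2m$, are disjoint and cover measure at least $9/10$. Put
$$C_j=(T^{c^{-1}}T^{a^j}D)\setminus(Y_0\cup B).$$
Each translate has measure at least $9/(20m)$, and $\mu(Y_0\cup B)\le1/10$. So at most $2m/5$ of the sets $C_j$ have measure less than $1/(5m)$. Choose distinct indices $j_1,\dots,j_m$ with $\mu(C_{j_i})\ge1/(5m)$.

\emph{Matching.} Let $\ell$ be the least integer with $10m^2\rho^{2\ell}\le N^{-2}$. Then $\ell=O(N)$. For each $i$, run through the words $w\in K$ with $|w|\le\ell$. At each step, match every unmatched $x\in B_i$ to $T^wx$, provided that this is an unmatched point of $C_{j_i}$.

Let $B_i'\subset B_i$ and $C_i'\subset C_{j_i}$ be the sets left unmatched. Then $\mu(C_i')\ge1/(10m)$, and $T^wB_i'$ is disjoint from $C_i'$ whenever $|w|\le\ell$. Hence
$$0=\langle M^\ell1_{B_i'},1_{C_i'}\rangle\ge\mu(B_i')\mu(C_i')-\rho^\ell\sqrt{\mu(B_i')\mu(C_i')},$$
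so $\mu(B_i')\le10m\rho^{2\ell}$. The set $B^*$ of matched points of $B$ therefore satisfies $\mu(B\setminus B^*)\le N^{-2}$.

Let $\pi$ exchange matched pairs, and let $\omega$ be the corresponding word. Then (1) holds. Also $\mu(Y)\le2/N$ and $\int_Y\varphi(|\omega|)\,d\mu\le2\varphi(\ell)/N$, which tends to $0$ as $N\to\infty$. So (2) holds for large $N$.

\emph{Decoding.} Let $E$ be the complement of $\bigcup_{|j|\le2N}T^{a^j}B^*$. By ergodicity of $T^a$,
$$\mu(E)\le\frac{4N+1}{N^2}+\mu\Big(\bigcap_{|j|\le N}T^{a^j}Y_0\Big)\to0.$$
Let $\zeta$ be generated by $B^*$, $D$ and the sets $E\cap C$ for $C\in\xi$. These are at most $q+2$ sets, and their measures tend to $0$. So $H(\zeta)<\delta$ for large $N$.

A sigma-algebra as in (3) contains each set $B^*\cap B_i=B^*\cap R^{-1}T^{a^{j_i}}D$. Every cell of $\xi$ is the union of its intersection with $E$ and some of the sets $T^{a^j}(B^*\cap B_i)$, $|j|\le2N$. This proves (3).
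\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Suppose $r\ge3$. Fix $\delta\le1/20$ smaller than $f(T)$, which is positive. Let $\xi_1$ be the base partition of $T$. Given $\xi_n$, apply Lemma \ref{L:store} with tolerance $2^{-n}\delta$ and with $Y_0=Y_1\cup\dots\cup Y_{n-1}$. This gives $\zeta_n,\omega_n,\pi_n,Y_n$. Let $\xi_{n+1}$ be the partition defined by $\omega_n$.

The sets $Y_n$ are disjoint. Let $\omega=\omega_n$ on $Y_n$ and $\omega=e$ elsewhere. Then $\pi(x)=T^{\omega(x)}x$ is a measure-preserving involution, and $\varphi(|\omega|)$ is integrable. Define
$$U^c=T^c\pi,\qquad U^s=T^s\quad\text{for }s\in S\setminus\{c\}.$$

The orbits of $\langle S\setminus\{c\}\rangle$ are subtrees common to the two Schreier graphs, and $\pi$ preserves them. After they are contracted, the $U$-edge $(x,c)$ and the $T$-edge $(\pi x,c)$ have the same endpoints. So the Schreier graph of $U$ on each $T$-orbit is a tree. That is, $U$ is essentially free and has the same orbits as $T$. We have $\alpha(c,x)=\beta(c,x)=c\,\omega(x)$. The moment condition for all $g$ follows from the cocycle identity and the subadditivity of $\varphi$.

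The join $\zeta=\bigvee_n\zeta_n$ has entropy less than $\delta$. By Lemma \ref{L:store}(3), the $U$-invariant sigma-algebra it generates contains every $\xi_n$. So $\omega$ is measurable for this sigma-algebra, which is then invariant under $\pi$ and hence under $T$. Since it contains $\xi_1$, it is the full sigma-algebra. Thus $\zeta$ generates for $U$, and
$$f(U)\le F(U,\zeta)\le H(\zeta)<\delta<f(T).$$

Now let $r=2$ and $S=\{s_1,s_2\}$. Let $T_0,U_0$ be the actions of $\langle a,b,c\rangle$ just constructed. On $X\times\{0,1\}$ with the normalized measure, define
\begin{align*}
T^{s_1}(x,0)&=(T_0^ax,0),&T^{s_1}(x,1)&=(T_0^bx,1),\\
T^{s_2}(x,0)&=(x,1),&T^{s_2}(x,1)&=(T_0^cx,0).
\end{align*}
Define $U$ from $U_0$ in the same way. Collapsing the edges from $(x,0)$ to $(x,1)$ turns the two Schreier graphs into $\G_{T_0}$ and $\G_{U_0}$. So $T$ and $U$ are essentially free and ergodic, they have the same orbits, and they satisfy the moment condition.

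Before normalization, these graphs are trees over $X$ with $\chi=-2$. Halving the measure replaces $H(\eta)-H(\theta)$ with $\frac12(H(\eta)-H(\theta))+\frac12\chi\log2$. So Lemmas \ref{L:action} and \ref{L:collapse} give
$$f(U)=\tfrac12f(U_0)-\log2<\tfrac12f(T_0)-\log2=f(T)<\infty.$$
In particular, both actions are finitely generated.
\end{proof}

\appendix

\section{Open problems}\label{S:open}
\begin{enumerate}
\item Does every Shannon OE preserve the $f$-invariant? Applying Proposition \ref{P:handles} in both directions proves this when both cocycles satisfy $\liminf_L\tau(L)\log L=0$. The obstacle in general is the term $\eps\log L$, which is the cost of saying where the handles are attached.
\item Can $T$ and $U$ both be Bernoulli shifts in Theorem \ref{thm:sharp}? By Theorem \ref{thm:main}, Bernoulli shifts with different finite base entropies are never $\rL^1$-OE. Can they be $\rL^p$-OE for some $p<1$?
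\end{enumerate}

\begin{thebibliography}{CJLT}

\bibitem[Aus]{Aus} T. Austin, \emph{Behaviour of entropy under bounded and integrable orbit equivalence}, Geom. Funct. Anal. 26 (2016), 1483--1525.

\bibitem[Bel]{Bel} R. M. Belinskaya, \emph{Partitions of Lebesgue space in trajectories defined by ergodic automorphisms}, Funct. Anal. Appl. 2 (1968), 190--199.

\bibitem[Bow1]{Bow1} L. Bowen, \emph{A measure-conjugacy invariant for free group actions}, Ann. of Math. 171 (2010), 1387--1400.

\bibitem[Bow2]{Bow2} L. Bowen, \emph{Non-abelian free group actions: Markov processes, the Abramov--Rohlin formula and Yuzvinskii's formula}, Ergodic Theory Dynam. Systems 30 (2010), 1629--1663.

\bibitem[Bow3]{Bow3} L. Bowen, \emph{Orbit equivalence, coinduced actions and free products}, Groups Geom. Dyn. 5 (2011), 1--15.

\bibitem[BL]{BL} L. Bowen and Y. F. Lin, \emph{Entropy for actions of free groups under bounded orbit-equivalence}, arXiv:2201.05883.

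\bibitem[CJLT]{CJLT} A. Carderi, M. Joseph, F. Le Ma\^itre and R. Tessera, \emph{Belinskaya's theorem is optimal}, arXiv:2201.06662.

\bibitem[Cor]{Cor} C. Correia, \emph{Odomutants and flexibility results for quantitative orbit equivalence}, arXiv:2504.02021.

\bibitem[Gab]{Gab} D. Gaboriau, \emph{Co\^ut des relations d'\'equivalence et des groupes}, Invent. Math. 139 (2000), 41--98.

\bibitem[KST]{KST} A. S. Kechris, S. Solecki and S. Todorcevic, \emph{Borel chromatic numbers}, Adv. Math. 141 (1999), 1--44.

\bibitem[KL1]{KL1} D. Kerr and H. Li, \emph{Entropy, Shannon orbit equivalence, and sparse connectivity}, Math. Ann. 380 (2021), 1497--1562.

\bibitem[KL2]{KL2} D. Kerr and H. Li, \emph{Entropy, virtual Abelianness, and Shannon orbit equivalence}, arXiv:2202.10795.

\bibitem[Kes]{Kes} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959), 336--354.

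\bibitem[PR]{PR} W. Plandowski and W. Rytter, \emph{Application of Lempel--Ziv encodings to the solution of word equations}, ICALP 1998, Lecture Notes in Comput. Sci. 1443, 731--742.

\bibitem[Pud]{Pud} D. Puder, \emph{Primitive words, free factors and measure preservation}, Israel J. Math. 201 (2014), 25--73.

\bibitem[RW]{RW} D. J. Rudolph and B. Weiss, \emph{Entropy and mixing for amenable group actions}, Ann. of Math. 151 (2000), 1119--1150.

\bibitem[Sew]{Sew} B. Seward, \emph{Krieger's finite generator theorem for actions of countable groups I}, Invent. Math. 215 (2019), 265--310.

\bibitem[Sho]{Sho} Y. Shomroni, \emph{Probabilistic Hanna Neumann conjectures}, with an appendix joint with N. Ta Shma, arXiv:2601.00053.

\bibitem[Sta]{Sta} J. R. Stallings, \emph{Topology of finite graphs}, Invent. Math. 71 (1983), 551--565.

\end{thebibliography}

\end{document}
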